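\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\defn}[1]{\medskip\noindent{\sc #1:}}

\title[Injective symbolic dynamics for flows]{Injective symbolic dynamics for\\ all hyperbolic measures of a flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^{1+\beta}$ vector field on a closed manifold, with zeroes allowed, we construct one locally compact topological Markov flow that codes all hyperbolic measures, with no lower bound on their Lyapunov exponents. The coding has summable variations, is one-to-one on the regular set, and has exactly one irreducible component for each homoclinic class of measures. If only the measures with no transverse exponent in $[-\chi,\chi]$ are coded, for some $\chi>0$, then the coding is H\"older continuous. The same results hold for diffeomorphisms, which answers a question of Buzzi.
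\end{abstract}

\maketitle

\section{Introduction}

Sarig's countable Markov partitions for surface diffeomorphisms \cite{Sar} made symbolic methods available in non-uniformly hyperbolic dynamics. They were extended to diffeomorphisms in any dimension in \cite{BO1}, and to flows of positive speed in \cite{LS,BCL,LMN}. Flows with fixed points were recently treated by Li and Liu \cite{LL} and by Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY}.

These codings have two limitations. They depend on a threshold $\chi>0$ for the Lyapunov exponents, and the union of the codings for a sequence of thresholds tending to zero is infinite-to-one. Also, for a fixed threshold, they are only finite-to-one. In this paper we remove both limitations.

Let $X$ be a $C^{1+\beta}$ vector field ($0<\beta\le1$) on a $C^\infty$ closed Riemannian manifold $M$. Let $\vf$ be its flow, and let $\chi\geq0$.

\defn{$\chi$-hyperbolic measure} An invariant probability measure is \emph{$\chi$-hyperbolic} if it gives no mass to the zeroes of $X$ and, almost everywhere, no Lyapunov exponent transverse to $X$ belongs to $[-\chi,\chi]$. The $0$-hyperbolic measures are called \emph{hyperbolic}.

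\medskip
The remaining terms are defined in Section \ref{s.prelim}.

\begin{maintheorem}
For each $\chi\geq0$ and $K\geq2$ there are a locally compact topological Markov flow $(\Sigma_r,\sigma_r)$ and a map $\pi_r:\Sigma_r\to M$, with $\pi_r\circ\sigma_r^t=\vf^t\circ\pi_r$ for all $t$, such that:
\begin{enumerate}[{\rm(1)}]
\item There are $C,\lambda>0$ such that, if $a,b\in\Sigma$ agree on $[-n,n]$, then
$$|r(a)-r(b)|\le C\varrho_n,\qquad d(\pi_r(a,t),\pi_r(b,s))\le C\|X(\pi_r(a,t))\|\,(\varrho_n+|t-s|).$$
Here $\varrho_n=e^{-\lambda n}$ if $\chi>0$, and $\varrho_n=(n+1)^{-K}$ if $\chi=0$.
\item An invariant probability measure is carried by $\pi_r[\Sigma_r^\#]$ if and only if it is $\chi$-hyperbolic.
\item $\pi_r$ is injective on $\Sigma_r^\#$.
\item The ergodic measures coded by an irreducible component are exactly the $\chi$-hyperbolic measures of one homoclinic class. Distinct components give distinct classes.
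\end{enumerate}
If local compactness is not required, one can have in addition $\Sigma_r^\#=\Sigma_r$, so that $\pi_r$ is injective everywhere.
\end{maintheorem}

For $\chi>0$, part (1) is the $X$-scaled H\"older continuity of \cite{BCLLY}. Thus the theorem contains the main coding theorems of \cite{BCLLY,LL}, with ``finite-to-one'' replaced by ``one-to-one''. For $\chi=0$, H\"older continuity is impossible in general; see Section \ref{s.appl}. We do not know whether local compactness and injectivity on all of $\Sigma_r$ can hold together (compare \cite[Question 4]{Buz}).

\subsection{Scheme of proof}

The proof has two stages. The first gives a coding that is usually infinite-to-one.

\begin{theorem}\label{t.first}
There are a locally finite graph $\cG$, a roof function $r$ over $\Sigma(\cG)$ and a semiconjugacy $\pi_r$ satisfying parts {\rm(1)} and {\rm(2)} of the Main Theorem. To each ergodic $\chi$-hyperbolic measure $\mu$ is attached an irreducible component $G(\mu)$ of $\cG$ that codes it.
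\end{theorem}

The second stage selects one symbolic orbit above almost every orbit. A graph morphism $\Theta:\widehat G\to G$ induces a map of shifts, and a map $\Theta_r$ from the suspension with roof $r\circ\Theta$ to the suspension with roof $r$.

\begin{theorem}\label{t.second}
For the coding constructed in Theorem \ref{t.first}, let $G=G(\mu)$. There are a locally finite irreducible graph $\widehat G$ and a graph morphism $\Theta:\widehat G\to G$ such that $\pi_r\circ\Theta_r$ is injective on the regular set, and the image of this set carries every $\nu$ with $G(\nu)=G$. If local finiteness is not required, all bi-infinite paths of $\widehat G$ can be made regular.
\end{theorem}

Theorem \ref{t.first} follows the plan of Bowen \cite{Bow} and Sarig \cite{Sar}: pseudo-orbits, shadowing, and an inverse theorem. Lyapunov norms with $\chi=0$ were introduced by Ben Ovadia \cite{BO2}. He obtained a finite-to-one coding with summable variations of the ``recurrently strongly temperable'' orbits of a diffeomorphism, and left open whether these carry every hyperbolic measure. In his construction, the speed at which chart sizes may vary is a function of the chart size. Here it is a small multiple of the \emph{local contraction rate}. That rate has a positive time average for every hyperbolic measure, so ordinary temperedness is enough.

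Theorem \ref{t.second} uses an analogue of the magic words with which Buzzi \cite{Buz} made Sarig's coding injective, for diffeomorphisms and $\chi>0$. His procedure destroys irreducibility. To keep it, we route some of the loops of one component through all the other components. Local compactness is recovered by a final recoding, at the same price as in the appendix of \cite{Buz}: injectivity holds on the regular set. The identification of components with homoclinic classes adapts an argument of Buzzi, Crovisier and Sarig \cite{BCS}.

\subsection{Applications}\label{s.appl}

\begin{corollary}
The map $(\pi_r)_*$ is an entropy-preserving affine bijection from the invariant probability measures of $\sigma_r$ onto the $\chi$-hyperbolic measures of $\vf$. It induces a length-preserving bijection between the closed orbits of $\sigma_r$ and the $\chi$-hyperbolic closed orbits of $\vf$.
\end{corollary}

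\begin{proof}
The set $\Sigma_r^\#$ carries all invariant probability measures. By the Lusin--Suslin theorem, $\pi_r$ is a Borel isomorphism from this set onto its image. Now apply part (2).
\end{proof}

\begin{corollary}\label{c.diffeo}
Let $f$ be a $C^{1+\beta}$ diffeomorphism of a closed manifold $N$, and let $\chi\geq0$, $K\ge2$. There are a locally compact topological Markov shift $\Sigma$ and $\pi:\Sigma\to N$ with $\pi\circ\sigma=f\circ\pi$ such that:
\begin{enumerate}[{\rm(1)}]
\item $d(\pi a,\pi b)\le C\varrho_n$ whenever $a,b$ agree on $[-n,n]$;
\item $\pi$ is injective on $\Sigma^\#$, and $\pi[\Sigma^\#]$ carries exactly the measures with no exponent in $[-\chi,\chi]$;
\item irreducible components correspond bijectively to homoclinic classes of such measures.
\end{enumerate}
If local compactness is not required, $\pi$ can be made injective on $\Sigma$.
\end{corollary}

Buzzi asked whether a surface diffeomorphism has a continuous finite-to-one, or even injective, coding of all its hyperbolic measures \cite[Question 3]{Buz}. The case $\chi=0$ answers this positively, in every dimension. A Borel version had been obtained in \cite{BB}. The case $\chi>0$ gives, for each homoclinic class, the H\"older, injective and transitive coding asked for in \cite[Question 2]{Buz}. By \cite[Theorem 1.4]{Buz}, a surface diffeomorphism has no H\"older coding of all its ergodic measures of positive entropy when their exponents accumulate at zero. So the rate $\varrho_n$ cannot be exponential for $\chi=0$.

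\subsection{Preliminaries}\label{s.prelim}

Graphs are directed and countable. Paths are concatenated at a common end vertex, $|\ell|$ is the number of edges of a path $\ell$, and $\ell^\infty$ is the periodic repetition of a closed path.

\defn{Topological Markov shift} This is the space $\Sigma=\Sigma(G)$ of bi-infinite paths of a graph $G$, with the shift $\sigma$. It is \emph{locally compact} if $G$ is locally finite. A path is \emph{regular} if some vertex occurs in it infinitely often in the future, and some vertex infinitely often in the past. The regular paths form $\Sigma^\#$. An \emph{irreducible component} is a maximal strongly connected subgraph containing a cycle.

\defn{Topological Markov flow} This is the suspension flow $\sigma_r$ on $\Sigma_r=\{(a,t):a\in\Sigma,\ 0\le t<r(a)\}$, where $r$ is continuous and bounded away from $0$ and $\infty$. The part above $\Sigma^\#$ is $\Sigma_r^\#$.

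\medskip
We use Pesin's stable manifold theorem in the following form \cite{Rue,BP}. Let $\mu$ be ergodic and hyperbolic. For $\mu$-a.e.\ $x$, the set $W^s(x)$ of points whose forward orbit approaches that of $x$ exponentially fast is an immersed submanifold. Its dimension is the number of negative exponents, and its tangent vectors are contracted exponentially. Let $W^{cs}(x)$ be its saturation by the flow, and define $W^{cu}(x)$ by reversing time.

\defn{Homoclinic relation} Two ergodic hyperbolic measures $\mu,\nu$ are \emph{homoclinically related} if, for all $x$ in a set of positive $\mu$-measure and all $y$ in a set of positive $\nu$-measure, $W^{cu}(x)$ has a transverse intersection with $W^{cs}(y)$, and so does $W^{cs}(x)$ with $W^{cu}(y)$.

\medskip
By the inclination lemma, this is an equivalence relation \cite[Section 10]{BCL}. The argument takes place along orbits that return to Pesin blocks and is not affected by zeroes of $X$. Its classes, the \emph{homoclinic classes}, are used in this generality in \cite{BCLLY,LL}.

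\section{A coding with no threshold: proof of Theorem \ref{t.first}}

\subsection{Normalizations}

Embed $M$ in some $\R^d$, and let $q$ be the nearest point projection of a tubular neighbourhood onto $M$. Extend $X$ to this tube by $X(q(y))+(\chi+1)(q(y)-y)$, and then to a compactly supported $C^{1+\beta}$ field on $\R^d$. In the tube, the distance to $M$ decays like $e^{-(\chi+1)t}$. Hence an orbit that stays in the tube for all times lies in $M$. Measures on $M$ only acquire the exponent $-(\chi+1)$, so $\chi$-hyperbolicity is unchanged.

After a linear change of time, we may assume that $|X|\le1$ and $\chi,\|DX\|\le10^{-6}$. Then $\|D\vf^t-{\rm Id}\|\le1/500$ for $|t|\le10^3$, so the velocity of an orbit is almost constant during such times. Writing $N_v=X(v)^\perp$ for $X(v)\neq0$, we get:
\begin{equation}\label{e.cross}
\begin{array}{l}
\text{if $|x-v|\le|X(v)|$, the orbit of $x$ meets $v+N_v$ at exactly one}\\
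\text{time $t\in[-10^3,10^3]$, and $|t|\le2|x-v|/|X(v)|$.}
\end{array}
\end{equation}
Let $\Pi_x$ be the orthogonal projection onto $N_x$, and let $\Psi^t_x=\Pi_{\vf^tx}D\vf^t_x\Pi_x$ be the linear Poincar\'e flow. Its Lyapunov exponents are those transverse to $X$.

We fix a large integer $m$ and put $\ve=m^{-2}$. In this section, $C$ denotes constants that do not depend on $m$. All inequalities are asserted for $m$ large enough in terms of $X,\beta,\chi,K$.

\subsection{Hyperbolicity parameters}

For $x\in M$ with $X(x)\ne0$, let $E^s_x$ be the space of $\xi\in N_x$ with $\int_0^\infty e^{2\chi t}|\Psi^t\xi|^2dt<\infty$. Define $E^u_x$ in the same way with $\Psi^{-t}$. Suppose that $N_x=E^s_x\oplus E^u_x$, and let $P^s_x,P^u_x$ be the associated projections, extended by zero on $X(x)$. Define
$$S_x(\xi)=\int_0^\infty e^{2\chi t}|\Psi^tP^s_x\xi|^2dt,\qquad U_x(\xi)=\int_0^\infty e^{2\chi t}|\Psi^{-t}P^u_x\xi|^2dt,$$
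$$H(x)=10^6+|X(x)|^{-1}+\|S_x\|+\|U_x\|,\qquad \Gamma_x(t)=\Big|\int_0^t\frac{d\theta}{H(\vf^\theta x)}\Big|.$$
We have $S_x(\xi)\ge900|P^s_x\xi|^2$ and
\begin{equation}\label{e.S}
S_x(\xi)=\int_0^te^{2\chi\theta}|\Psi^\theta P^s_x\xi|^2d\theta+e^{2\chi t}S_{\vf^tx}(\Psi^t\xi).
\end{equation}
The same holds for $U$ with time reversed. It follows that $\|P_x^{s}\|,\|P_x^{u}\|\le H(x)^{1/2}$, and that $H(\vf^tx)\le1.1H(x)$ for $|t|\le10$. Differentiating \eqref{e.S} gives, for $t\ge0$,
\begin{equation}\label{e.contr}
S_{\vf^tx}(\Psi^t\xi)\le e^{-2\chi t-\Gamma_x(t)}S_x(\xi),\qquad U_{\vf^{-t}x}(\Psi^{-t}\xi)\le e^{-2\chi t-\Gamma_x(-t)}U_x(\xi).
\end{equation}

\defn{The level $L$} Put $L=L^++L^-$, where
$$L^\pm(x)=\int_0^\infty e^{-\ve\Gamma_x(\pm t)}H(\vf^{\pm t}x)\,dt.$$
Then $L\ge H\geq 10^6$ and
\begin{equation}\label{e.slow}
L(\vf^tx)\le e^{\ve\Gamma_x(t)}L(x).
\end{equation}

\defn{The set $Y$} It consists of the points $x$ as above such that $L(x)<\infty$ and $\liminf L(\vf^tx)<\infty$ both as $t\to+\infty$ and as $t\to-\infty$. It is an invariant Borel set.

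\begin{lemma}\label{l.meas}
An invariant probability measure on $M$ is $\chi$-hyperbolic if and only if it is carried by $Y$.
\end{lemma}

\begin{proof}
We may assume that the measure $\mu$ is ergodic. If $\mu(Y)=1$, then $\Gamma_x(t)/|t|\to\int H^{-1}d\mu>0$ almost everywhere, and \eqref{e.contr} shows that $\mu$ is $\chi$-hyperbolic.

Conversely, let $\mu$ be $\chi$-hyperbolic. The Oseledets theorem gives the splitting and $H<\infty$ almost everywhere. Since $\log H$ has bounded increments along orbits, $t^{-1}\log H(\vf^tx)$ converges almost everywhere by Birkhoff's theorem. The limit is $0$ by recurrence. As $\Gamma_x$ grows linearly, $L(x)<\infty$. Recurrence then gives $x\in Y$.
\end{proof}

The \emph{data} of $x\in Y$ is the point $D(x)=(x,P^s_x,S_x,U_x,L^+(x),L^-(x))$ of a Euclidean space. It is bounded on each set $\{L\le n\}$. By \eqref{e.S} and the definition of $L^\pm$, the map $t\mapsto D(\vf^tx)$ is $L(x)^C$-Lipschitz on $[-10,10]$. Also, for $|t|\le10$, changing $(x,P^s_x,S_x,U_x)$ by $\delta\le L(x)^{-C}$ changes $H(\vf^tx)$ by at most $L(x)^C\delta^\beta$.

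\subsection{The graph and shadowing}

For each integer $n$, choose a finite subset of $Y\cap\{n\le L<n+1\}$ whose data are $(n+1)^{-2m}$-dense among the data of that set. Let $V$ be the union of these finite sets. For $v\in V$, put
$$B_v=\{x\in Y\cap(v+N_v):|D(x)-D(v)|<L(v)^{-m}\}.$$
By \eqref{e.cross} and the Lipschitz bound, every orbit segment in $Y$ of duration $1/100$ meets some $B_v$.

\defn{The graph $\cG$} Its vertex set is $V$. There is an edge $e=(v,w)$ if $\vf^\tau y\in B_w$ for some $y\in B_v$ and $\tau\in[1,2]$. We fix one such pair $(y_e,\tau_e)$ for each edge.

\medskip
For a path $a$, write $L_n=L(a_n)$ and $\gamma_n=1/H(a_n)$. Let $\Gamma_n$ be the sum of the $\gamma_i$ over $0\le i<n$, or over $n\le i<0$ if $n<0$. By \eqref{e.slow},
\begin{equation}\label{e.slow2}
|\log(L_{n+1}/L_n)|\le4\ve\gamma_n.
\end{equation}
Hence $\cG$ is locally finite. Moreover $\gamma_i\ge1/L_i$, so $\Gamma_n\ge|n|e^{-4\ve\Gamma_n}/L_0$. Therefore
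\begin{equation}\label{e.Gamma}
e^{5\ve\Gamma_n}\ge\ve|n|/L_0 .
\end{equation}
In particular $\Gamma_n\to\infty$ along every path.

On $N_v=E^s_v\oplus E^u_v$ we use the norm $\|\xi\|=\max(S_v(\xi),U_v(\xi))^{1/2}$. It satisfies $|\xi|\le\|\xi\|\le L(v)^{1/2}|\xi|$. The \emph{domain at $v$} is the ball $\{\xi\in N_v:|\xi|\le L(v)^{-m/4}\}$, which we identify with its translate by $v$. For an edge $e=(v,w)$, the \emph{holonomy} on this domain is
$$f_e(\xi)=\vf^{T_e(\xi)}(v+\xi)-w\in N_w,$$
where $T_e(\xi)\in(0.9,2.1)$ is the crossing time given by \eqref{e.cross}.

Write $L=L(v)$, $\gamma=1/H(v)$ and $\eta=L^{-\beta m/5}$. The function $T_e$ is $L^C$-Lipschitz, and $|T_e(\xi)-\tau_e|\le L^C(|\xi|+L^{-m})$. The derivative $Df_e(\xi)$ is $D\vf^{T_e(\xi)}$ followed by the projection onto $N_w$ along the vector field. Hence it is within $L^{C-\beta m/4}$ of $\Psi^{\tau_e}_{y_e}$. The latter is within $L^{C-m}$ of the block diagonal map
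$$A_e=A_e^s\oplus A_e^u=P^s_w\Psi^{\tau_e}_{y_e}P^s_v+P^u_w\Psi^{\tau_e}_{y_e}P^u_v.$$
Using \eqref{e.contr}, we obtain $f_e=A_e+g_e$ with
\begin{equation}\label{e.hyp}
\|A^s_e\|,\ \|(A^u_e)^{-1}\|\le e^{-\chi-\gamma/3},\qquad\|g_e(0)\|\le L^{C-m},\qquad{\rm Lip}(g_e)\le\eta .
\end{equation}
Since $\gamma\ge1/L$, every fixed positive power of $\eta$ is much smaller than $\gamma$ when $m$ is large. Along a path, we write $f_n,A_n,g_n,\eta_n$ for the objects attached to the edge $(a_n,a_{n+1})$. A \emph{holonomy orbit} is a sequence of points $\xi_n$ in the domains at $a_n$ with $\xi_{n+1}=f_n(\xi_n)$.

\begin{lemma}[Shadowing]\label{l.shadow}
Every $a\in\Sigma(\cG)$ has a unique bi-infinite holonomy orbit, and it satisfies $\|\xi_n\|\le L_n^{-3m/4}$. The difference $\delta_n$ of two holonomy orbits over an interval $[i,j]\ni0$ satisfies
\begin{equation}\label{e.diff}
\|\delta_0\|\le\max_{n\in\{i,j\}}e^{-\chi|n|-\Gamma_n/4}\|\delta_n\|.
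\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_n=L_n^{-3m/4}$. By \eqref{e.slow2}, $|\log(\rho_{n+1}/\rho_n)|\le3\gamma_n/m$. On the compact convex product of the balls $\{\|\xi_n\|\le\rho_n\}$, consider the continuous map $\xi\mapsto\tilde\xi$ given by
$$\tilde\xi_{n+1}^{\,s}=A^s_n\xi^s_n+g^s_n(\xi_n),\qquad\tilde\xi_n^{\,u}=(A^u_n)^{-1}\big(\xi^u_{n+1}-g_n^u(\xi_n)\big).$$
By \eqref{e.hyp}, it sends the product into itself. The Schauder--Tychonoff theorem gives a fixed point, which is a holonomy orbit.

If $\|\delta^u_n\|\ge\|\delta^s_n\|$, then \eqref{e.hyp} gives the same inequality at $n+1$, and $\|\delta_{n+1}\|\ge e^{\chi+\gamma_n/4}\|\delta_n\|$. Consequently, if $\|\delta^u_{n+1}\|<\|\delta^s_{n+1}\|$, then the same inequality holds at $n$, and $\|\delta_{n+1}\|\le e^{-\chi-\gamma_n/4}\|\delta_n\|$. This proves \eqref{e.diff}. Uniqueness follows because $\|\delta_n\|\le1$ and $\Gamma_n\to\infty$.
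\end{proof}

Define $\pi(a)=a_0+\xi_0$, $r(a)=T_{(a_0,a_1)}(\xi_0)$ and $\pi_r(a,t)=\vf^t\pi(a)$. Then $\pi(\sigma a)=\vf^{r(a)}\pi(a)$. The orbit of $\pi(a)$ stays in the tube, so it lies in $M$.

Suppose that $a,b$ agree on $[-n,n]$. By \eqref{e.diff} and \eqref{e.slow2},
$$|\pi(a)-\pi(b)|\le2L_0^{-3m/4}e^{-\chi n}\max_\pm e^{-\Gamma_{\pm n}/5}.$$
For $n\geq1$, the maximum is at most $(L_0/\ve n)^K$ by \eqref{e.Gamma}. So the right side is at most a constant times $L_0^{-m/2}\varrho_n$. Since $1/L_0\le|X(a_0)|\le2|X(\pi a)|$ and $T_e$ is $L_0^C$-Lipschitz, part (1) of the Main Theorem holds for this coding.

\subsection{The inverse theorem}

\begin{lemma}\label{l.inverse}
Let $a\in\Sigma^\#(\cG)$ and $z=\pi(a)$. Then:
\begin{enumerate}[{\rm(a)}]
\item $z\in Y$ and $\dim E^u_z=\dim E^u_{a_0}$. Vectors of $N_z\setminus E^s_z$ have unbounded forward orbits under $\Psi$, and vectors of $N_z\setminus E^u_z$ have unbounded backward orbits.
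\item $H(z)/H(a_0)$ and $L(z)/L(a_0)$ belong to $[1/2,2]$.
\item The map $D\circ\pi$ is continuous on $\Sigma^\#(\cG)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_n=\pi(\sigma^na)=\vf^{t_n}z$, where $t_{n+1}-t_n=r(\sigma^na)$ and $t_0=0$. Let $y_n$ be the point $y_e$ of the edge $(a_n,a_{n+1})$. Identify $N_{z_n}$ with $N_{a_n}$ by orthogonal projection. This moves unit vectors by at most $L_n^{C-3m/4}$. With this identification, $\Psi^{t_{n+1}-t_n}_{z_n}$ is within $\eta_n$ of $A_n$.

\smallskip\noindent
\emph{The splitting.} By \eqref{e.slow2} and \eqref{e.hyp}, the cones $\{\|\xi^s\|\le\eta_n^{1/2}\|\xi^u\|\}$ are forward invariant, and the cones $\{\|\xi^u\|\le\eta_n^{1/2}\|\xi^s\|\}$ are backward invariant. Taking limits in the Grassmannians, we find invariant families of subspaces $F^u_n,F^s_n$ in these cones, of the same dimensions as $E^u_{a_n},E^s_{a_n}$. At each step, vectors of $F^u_n$ are expanded by at least $e^{\gamma_n/4}$, and vectors of $F^s_n$ are contracted by at least this factor. Since $L_n\le L_0e^{4\ve\Gamma_n}$, we get $|\Psi^{t_n}\xi|\to\infty$ as $n\to+\infty$ for $\xi\notin F^s_0$.

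\smallskip\noindent
\emph{The forms $S$ and $U$.} For $\xi\in F^s_0$ and $n\ge0$, put
$$s_n=e^{2\chi t_n}S_{a_n}(\Psi^{t_n}\xi),\qquad i_n=\int_{t_n}^{t_{n+1}}e^{2\chi t}|\Psi^t\xi|^2dt\ \ge\ 0.8\,\gamma_ns_n .$$
Write \eqref{e.S} at $y_n$, for the time attached to the edge. Replace the orbit of $y_n$ by that of $z_n$, and the forms at its ends by $S_{a_n}$ and $S_{a_{n+1}}$. This gives
$$|s_n-s_{n+1}-i_n|\le L_n^C\eta_n^{1/2}s_n\le\gamma_n\eta_n^{1/3}s_n .$$
Thus $s_n\le e^{-\Gamma_n/2}s_0$. Also $\eta_n^{1/3}\le\eta_0^{1/3}e^{\Gamma_n/4}$ and $\sum_{n\ge0}\gamma_ne^{-\Gamma_n/4}\le5$. Summing, we get $|\sum_{n\ge0}i_n-s_0|\le5\eta_0^{1/3}s_0$. Hence $E^s_z=F^s_0$. Symmetrically, $E^u_z=F^u_0$. It follows that $P^s_z,S_z,U_z$ are within $\eta_0^{1/4}$ of $P^s_{a_0},S_{a_0},U_{a_0}$. Applying this to each $\sigma^na$, we find
$$|H(\vf^tz_n)-H(\vf^ty_n)|\le L_n^{-10}\qquad(0\le t\le3).$$

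\smallskip\noindent
\emph{The level.} For $n\geq0$, put
$$s'_n=e^{-\ve\Gamma_z(t_n)}L^+(a_n),\qquad i'_n=\int_{t_n}^{t_{n+1}}e^{-\ve\Gamma_z(t)}H(\vf^tz)\,dt\ \ge\ e^{-\ve\Gamma_z(t_n)}.$$
We compare in the same way with the identity
$$L^+(y)=\int_0^\tau e^{-\ve\Gamma_y(t)}H(\vf^ty)\,dt+e^{-\ve\Gamma_y(\tau)}L^+(\vf^\tau y)$$
at $y=y_n$. This gives $|s'_n-s'_{n+1}-i'_n|\le e^{-\ve\Gamma_z(t_n)}L_n^{-5}\le i'_n/10$. So $s'_n$ decreases. Since $\Gamma_z(t_n)\ge\Gamma_n/2$, it tends to zero along the occurrences of a recurring vertex. Therefore $L^+(z)=\sum i'_n$ is within a factor $2$ of $s'_0=L^+(a_0)$. The same holds for $L^-$. Since $L(z_n)\le2L_n$ and $a$ is regular, $z\in Y$. This proves (a) and (b).

\smallskip\noindent
\emph{Continuity.} Let $a^k\to a$ in $\Sigma^\#(\cG)$. Then $\pi(a^k)\to z$, and each $t_n(a^k)$ tends to $t_n$. Any limit of the spaces $E^s_{\pi(a^k)}$ has all its forward iterates in the stable cones. It is therefore contracted, and equals $E^s_z$. The same holds for $E^u$.

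For $\pi(a^k)$, the tail beyond $t_n$ of the integral defining $S$ is at most $2e^{-\Gamma_n/2}s_0$ once $k$ is large. So $S_{\pi(a^k)}\to S_z$, and likewise for $U$. Hence $H$ converges uniformly along bounded orbit segments. The tail of the integral defining $L^+$ is at most $2e^{-\ve\Gamma_n/2}L_n$, which is small if $n$ is a late occurrence of a recurring vertex. So $L^+$ converges, and likewise $L^-$.
\end{proof}

\defn{Lift} A \emph{lift} of a point $x$ is a regular path $b$ together with times $s_j$ such that $\vf^{s_j}x=\pi(\sigma^jb)$ and $s_{j+1}-s_j=r(\sigma^jb)$. We say that the lift \emph{reads} $b_j$ at time $s_j$.

\medskip
Let $x\in Y$, and suppose that $\vf^{s_j}x\in B_{b_j}$ with $1\le s_{j+1}-s_j\le2$ for all $j\in\Z$. Then $b$ is a path. It is regular by the definition of $Y$, and it is a lift by the uniqueness in Lemma \ref{l.shadow}. We call such lifts \emph{natural}. The times spent in $\bigcup_v B_v$ are $1/100$-dense. So natural lifts exist, and
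\begin{equation}\label{e.natural}
\begin{array}{l}
\text{if $\vf^tx\in B_u$, $\vf^{t'}x\in B_v$ and $t'\ge t+10$, then some}\\
\text{natural lift reads $u$ at time $t$ and $v$ at time $t'$.}
\end{array}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.first}]
Part (1) was proved above. We have shown that $\pi_r[\Sigma_r^\#]=Y$, so Lemma \ref{l.meas} gives part (2). Let $\mu$ be ergodic and $\chi$-hyperbolic. For each $v$, either almost every orbit avoids $B_v$, or almost every orbit meets it at arbitrarily large positive and negative times. By \eqref{e.natural}, the vertices of the second kind lie in one irreducible component. We call it $G(\mu)$. It contains all natural lifts of $\mu$-a.e.\ point.
\end{proof}

\section{Injective recoding: proof of Theorem \ref{t.second}}

In Section \ref{s.fibre}, $G$ is either $\cG$ or one of its irreducible components. Afterwards $G=G(\mu)$. All paths and lifts are taken in $G$, and $\Sigma=\Sigma(G)$.

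\subsection{The fibre graph}\label{s.fibre}

Let $Z_v=\{\pi(a):a\in\Sigma^\#,\ a_0=v\}$. A \emph{visit} of an orbit to $v$ is a time at which it lies in $Z_v$. Two vertices are \emph{neighbours}, written $u\sim v$, if $\vf^\theta Z_v$ meets $Z_u$ for some $|\theta|\le5$.

\begin{lemma}\label{l.nbr}
Each vertex has finitely many neighbours. If $u\sim v$ and $z\in Z_v$, then the orbit of $z$ meets $u+N_u$ at exactly one time $t\in[-900,900]$. Moreover $|t|<5.01$, and $\vf^tz$ lies in the domain at $u$.
\end{lemma}

\begin{proof}
Take $x\in Z_v$ and $|\theta|\le5$ with $\vf^\theta x\in Z_u$. Lemma \ref{l.inverse}(b) and \eqref{e.slow} give $L(u)\le5L(v)$, which proves the first claim. Since $L\ge10^6$,
$$|\vf^\theta z-u|\le2|z-x|+|\vf^\theta x-u|\le4L(v)^{-3m/4}+L(u)^{-3m/4}\le L(u)^{-m/2}.$$
Now apply \eqref{e.cross} to $\vf^\theta z$.
\end{proof}

In particular, two visits to the same vertex are more than $900$ apart.

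\defn{Fibre graph} For a path $a$, the graph $F(a)$ has as vertices the pairs $(n,u)$ with $u\sim a_n$. Those with a given $n$ form \emph{column} $n$. There are horizontal arrows $(n,u)\to(n+1,u)$, and vertical arrows $(n,u)\to(n,u')$ for each edge $u\to u'$, whenever both ends are vertices of $F(a)$. A directed path \emph{reads} the sequence of its second coordinates, with a new letter at each vertical arrow. A \emph{thread} is a bi-infinite directed path. A vertex is \emph{live} if it lies on a thread.

\medskip
Let $a\in\Sigma^\#$, with times $t_n$ as a lift of $x=\pi(a)$. Let $t(n,u)$ be the time within $5.01$ of $t_n$ at which the orbit of $x$ meets $u+N_u$.

\begin{lemma}\label{l.thread}
Every thread of $F(a)$ reads a lift of $x$, whose times are the numbers $t(n,u)$ along the thread. Every lift $(b_j,s_j)$ of $x$ is read by a thread. This thread can be chosen through any prescribed vertex $(n,b_j)$ with $t(n,b_j)=s_j$, or through all the vertices $(n,b_j)$ with $t_n=s_j$.
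\end{lemma}

\begin{proof}
We use the uniqueness of crossings. Along a horizontal arrow, $t(n,u)$ is constant. Along a vertical arrow, the crossing points are related by the holonomy, and the time increases by more than $0.9$. So a thread has boundedly many consecutive arrows of each kind. It crosses every column and reads a bi-infinite path. This path is regular because $a$ is regular and neighbours are finite in number. The crossing points form its holonomy orbit, so it is a lift.

Conversely, start from a pair $(n,j)$ with $b_j\sim a_n$ and $|s_j-t_n|<5.01$. Going forward, increase the index whose time is the smaller. Going backward, decrease the index whose time is the larger. All new pairs satisfy $|s_j-t_n|\le5$, so they give vertices of $F(a)$. If the first pair has $t_n=s_j$, then all such pairs are met.
\end{proof}

\defn{Germ} The \emph{$k$-germ} of a visit to $v$ at time $t$ is the finite set of words $b_{-k}\dots b_k$ over all lifts $(b_j,s_j)$ with $b_0\sim v$ and $|s_0-t|\le6$.

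\medskip
By Lemma \ref{l.nbr}, replacing $6$ by $900$ gives the same set. Write $\cW_k(a,n)$ for the $k$-germ of the visit to $a_n$ at time $t_n$, and put $I(a,n)=\cW_0(a,n)$. By Lemma \ref{l.thread}, $\cW_k(a,n)$ consists of the words read by threads and centred at a vertex of column $n$. Thus $I(a,n)$ is the set of live vertices of that column. We record four facts.

\begin{enumerate}[(F1)]
\item \emph{Semicontinuity.} Given $a\in\Sigma^\#$ and $k$, every $a'\in\Sigma^\#$ close enough to $a$ satisfies $\cW_k(a',0)\subset\cW_k(a,0)$. Indeed, columns are finite, so a diagonal argument turns threads of $F(a^i)$, with $a^i\to a$, into a thread of $F(a)$.

\item \emph{Locality.} Let $a,a'\in\Sigma^\#$ agree on an interval $J$, with $I(a,n)\subset I(a',n)$ at the finite endpoints of $J$. Then the part over $J$ of a thread of $F(a)$ is part of a thread of $F(a')$. Indeed, it can be continued from its end vertices.

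\item \emph{Equivalent paths.} Call two finite or half-infinite paths \emph{equivalent} if lifts of one orbit read them between the same end visits. Suppose that a lift reads $\ell$. By Lemma \ref{l.thread}, some lift of the same orbit reads $\ell'$ between the same end visits if and only if $\ell'$ is read by a directed path of $F(\ell)$ with end vertices $(0,\ell_0)$ and $(|\ell|,\ell_{|\ell|})$; one end is omitted in the half-infinite case. This condition does not involve the orbit. So we have an equivalence relation, and replacing portions of a lift by equivalent ones gives a lift of the same point.

\item \emph{Connecting visits.} Suppose that an orbit lies in $Z_u\cap B_u$ at time $t$ and in $Z_v\cap B_v$ at time $t'\ge t+10$. Then one lift passes through both visits. Before $t$ and after $t'$, it can be made to follow any given lifts through these visits. Indeed, insert the path given by \eqref{e.natural}. It stays in $G$ because its ends are in $G$, and the result is a lift by Lemma \ref{l.shadow}.
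\end{enumerate}

\begin{lemma}\label{l.transfer}
Let $k\geq 20$, and let $a,a'\in\Sigma^\#$ agree on $J=[i,j]$ and have the same $k$-germs at $i$ and at $j$. A vertex $(n,u)$ with $n\in J$ is live in $F(a)$ if and only if it is live in $F(a')$. The two corresponding visits to $u$ have the same $(k-20)$-germ. They have the same $k$-germ if $i+20<n<j-20$.
\end{lemma}

\begin{proof}
The first claim is (F2). Take a word in the germ of the visit for $a$, and a thread of $F(a)$ that reads it. The $k$ letters preceding the first vertex of the thread over $J$ come from a word of $\cW_k(a,i)=\cW_k(a',i)$. So they are also read by a thread of $F(a')$ arriving at that vertex. The same holds at the other end. We obtain a thread of $F(a')$ with the same part over $J$ and the same $k$ letters on each side of that part.

The central letter of our word is read within time $12$ of $t_n$. Hence it is at most $20$ letters away from the part over $J$, and it belongs to that part if $i+20<n<j-20$. So the new thread reads the central subword of radius $k-20$, and in the latter case the whole word. Its central letter is a neighbour of $u$, read within time $900$ of the visit for $a'$. This gives one inclusion, and the other follows by symmetry.
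\end{proof}

\subsection{Rigid germs}

From now on $G=G(\mu)$.

\defn{Rigid germ} A $k$-germ $\cW$ at $v$, with set of central letters $I$, is \emph{rigid} if it contains a word with central letter $v$ that has the following property: every $a\in\Sigma^\#$ equal to this word on $[-k,k]$ satisfies $\pi(a)\in B_v$ and $I(a,0)\subset I$. We let $R(\cW)$ be the set of points of $Z_v$ with $k$-germ $\cW$.

\medskip
If $\cW$ is rigid, then $R(\cW)\subset B_v$. By (F1) and Lemma \ref{l.inverse}(c), the $k$-germ of any point of $Z_v\cap B_v$ is rigid for all large $k$.

\begin{lemma}\label{l.rigid}
Let $\cW$ be a rigid $k$-germ at $v$. For $i\in\Z$, let $a^i\in\Sigma^\#$ and $n_i>0$ satisfy $a^i_0=a^i_{n_i}=v$ and $\cW_k(a^i,0)=\cW_k(a^i,n_i)=\cW$. Then the concatenation $c$ of the paths $a^i_{[0,n_i]}$ has $k$-germ $\cW$ at every junction.
\end{lemma}

\begin{proof}
Between two consecutive junctions, $F(c)$ is the corresponding part of $F(a^i)$. Call a word \emph{admissible} if it is a beginning of the right half $b_0\dots b_k$ of a word of $\cW$.

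Every admissible word is read by a forward infinite path of $F(c)$ starting in any given junction column. To see this, read it by a thread of $F(a^i)$ until the next junction column is reached. The unread remainder is admissible, or is empty and can be replaced by the current letter. Continue with a thread of $F(a^{i+1})$, and so on. Left halves are treated in the same way. So the germ of $c$ at each junction contains $\cW$. By rigidity, $I(c,n)=I$ at every junction $n$.

Conversely, we show by induction on the length that any word of at most $k+1$ letters, read by a thread of $F(c)$ from a junction column, is admissible. The thread reaches the next junction column after at least one vertical arrow, and it does so at a letter of $I$. What remains of the word is shorter, hence admissible, so it can be read by continuing in $F(a^i)$. Thus the whole word is read by a thread of $F(a^i)$ from column $0$, and is admissible. Left halves are treated in the same way. Finally, a left half and a right half of words of $\cW$ with the same central letter can be joined in $F(a^i)$, so together they form a word of $\cW$.
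\end{proof}

\subsection{A distinguished section}

Suppose first that all closed paths of $G$ project to one closed orbit. Periodic paths are dense in $\Sigma$, so $\pi(\Sigma)$ lies in this orbit. By (F4), some closed path is read during exactly one minimal period. A cycle mapped onto this path proves Theorem \ref{t.second} in this case.

We may therefore fix closed paths $\alpha,\omega$ that project to distinct closed orbits. There is $T>0$ such that
\begin{equation}\label{e.incomp}
\begin{array}{l}
\text{no orbit has one lift following $\alpha^\infty$ and another following $\omega^\infty$}\\
\text{during a common time interval of length $T$.}
\end{array}
\end{equation}
Otherwise $F(\alpha^\infty)$ would contain arbitrarily long directed paths reading subwords of $\omega^\infty$. By periodicity and a diagonal argument, it would contain a thread reading $\omega^\infty$.

Choose $v_0$ with $Z_{v_0}\cap B_{v_0}\ne\emptyset$, and a cylinder whose regular paths project into $Z_{v_0}\cap B_{v_0}$. Among these paths, take one for which $I(a,0)$ has the fewest elements. By (F1), $I(\cdot,0)$ is constant near it. We thus obtain a path $\kappa=\kappa^-\kappa^+$, with a \emph{mark} at the vertex $v_0$ where $\kappa^-$ and $\kappa^+$ meet, and a set $I_0$, such that:
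\begin{center}
whenever a lift reads $\kappa$, the visit at the mark is in $B_{v_0}$ and has $0$-germ $I_0$.
\end{center}
Extending $\kappa$, we may assume that it goes from the base vertex of $\alpha$ to that of $\omega$.

Fix a path $g$ from the base vertex of $\omega$ to that of $\alpha$, which begins with a power of $\omega$ and ends with a power of $\alpha$, each having more than $2T$ edges. Put $T_0=3|\kappa|$, which bounds the time needed to read $\kappa$, and $T_1=2T_0+T+20$. Let $N$ be large in terms of these choices, and put
$$W=\alpha^N\kappa\,\omega^N.$$
Let $R_0\subset Z_{v_0}\cap B_{v_0}$ be the set of points having a lift that reads $W$ with the mark at time $0$.

\begin{lemma}\label{l.overlap}
For $N$ large enough, the following hold.
\begin{enumerate}[{\rm(a)}]
\item Suppose that one lift reads $\kappa^+\omega^N$ from time $0$, and that another lift of the same point reads $W$ with the mark at a time $t>T_1$. Then this reading of $W$ starts after time $20$. The statement with time reversed also holds.
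\item Two visits of an orbit to $R_0$ are more than $T_1$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) failed, one lift would follow $\omega^\infty$ and the other $\alpha^\infty$ during $[T_0+20,T_0+20+T]$. This contradicts \eqref{e.incomp}.

As $N\to\infty$, the set $R_0$ shrinks to the point $\pi(\alpha^\infty\kappa\omega^\infty)$. If (b) failed for arbitrarily large $N$, this point would be periodic, with period in $[900,T_1]$. But it is asymptotic to distinct closed orbits in the past and in the future.
\end{proof}

\subsection{Excursions}

Let $(u_s)_{s\ge1}$ be a sequence in which every vertex of $G$ occurs infinitely often. At \emph{stage} $s$, list the finitely many sets $R(\cW)$, where $\cW$ is a rigid germ at $u_s$ of radius $|W|+20s$. This produces a sequence $R_1,R_2,\dots$. Let $v_j$ be the vertex of $R_j$, and $I_j$ the set of central letters of its germ. For $j\ge0$, let $Y_j$ be the set of points of $R_j$ whose orbit meets $R_j$ at arbitrarily large positive and negative times and never meets $R_i$ for $i<j$.

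The flow saturations of the sets $Y_j$ are pairwise disjoint. Each $\nu$ with $G(\nu)=G$ is carried by one of them. Indeed, $\nu$-a.e.\ orbit meets some $Z_v\cap B_v$, hence some $R_j$. Take the least $j$ for which this happens with positive probability, and use ergodicity and recurrence. (The sets $R_j$ are Boolean combinations of analytic sets, so they are universally measurable.)

\defn{Excursion} For $j\ge1$, a \emph{$j$-excursion} is a path read by a lift of a point of $Y_j$ between two consecutive visits to $R_j$. A \emph{$0$-excursion} is a path read by any lift between two consecutive visits to $R_0$, or after a last visit, or before a first visit. In all cases the lift is required to read $v_j$ at these visits.

\begin{proposition}\label{p.concat}
Let $c$ be a bi-infinite path obtained by concatenating $j$-excursions. The orbit of $\pi(c)$ visits $R_j$ exactly at the junctions, and never visits $R_i$ for $i<j$.
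\end{proposition}

\begin{proof}
Each excursion is a portion of a lift $a$ as in the definition.

Let $j\ge1$, and let $k$ be the radius of the germ defining $R_j$. By Lemma \ref{l.rigid}, the junctions are visits to $R_j$. Any visit of $\pi(c)$ occurs at a live vertex over one of the excursions, and Lemma \ref{l.transfer} compares it with a visit for the corresponding $a$. Membership in $R_0$, or in a set of an earlier stage, is decided by the $(k-20)$-germ. So these sets are not visited. The sets of the same stage as $R_j$ lie in $Z_{v_j}$. A visit to $v_j$ is either a junction or more than $20$ columns away from all junctions. In the latter case its $k$-germ is that of a visit for $a$ strictly inside the excursion. So it is not in $R_i$ for any $i\le j$ of that stage.

Let $j=0$. Each $a$ has $0$-germ $I_0$ at the finite ends of its excursion. So every vertex of $I_0$ in a junction column of $F(c)$ can be continued forever in both directions. By Lemma \ref{l.overlap}, the right half of $W$ is read from the initial junction of an excursion before the next junction column is reached. The same holds for the left half. Hence a thread of $F(c)$ reads $W$ at each junction, and $I(c,n)=I_0$ there. By Lemma \ref{l.overlap} again, a reading of $W$ with its mark elsewhere lies over a single excursion. By (F2), it would give a visit to $R_0$ inside that excursion for $a$, which is impossible.
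\end{proof}

A path equivalent to a $j$-excursion is a $j$-excursion, by (F3). Let $\cL_j$ contain exactly one path from each equivalence class of finite $j$-excursions. The representatives for $j=0$ will be specified further below.

\begin{corollary}\label{c.bij}
Concatenation followed by $\pi$ is a bijection from $\cL_j^\Z$ onto $Y_j$.
\end{corollary}

\begin{proof}
By Proposition \ref{p.concat}, the image lies in $Y_j$, and the point determines the junction times. So it determines each excursion up to equivalence, which gives injectivity. For $x\in Y_j$, (F4) gives an excursion between any two consecutive visits to $R_j$, since $R_j\subset B_{v_j}$. Replacing these by their representatives gives a lift of $x$.
\end{proof}

\subsection{Joining the components}

\begin{proposition}\label{p.join}
For each $j\ge1$ with $Y_j\ne\emptyset$, there are paths $e_j$ from $v_0$ to $v_j$ and $f_j$ from $v_j$ to $v_0$, of length at least $j$, with the following properties.
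\begin{enumerate}[{\rm(a)}]
\item The paths $e_jwf_j$, $e_jw^+$ and $w^-f_j$ are $0$-excursions, for all finite (possibly empty), right-infinite and left-infinite sequences $w,w^+,w^-$ of elements of $\cL_j$.
\item Different choices of $j$ or of the sequence give inequivalent excursions.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\ell\in\cL_j$. We construct $e_j$; the path $f_j$ is obtained by reversing time, which exchanges the roles of $\alpha$ and $\omega$.

\smallskip\noindent
{\sc Step 1: An orbit that leaves $R_0$ for good.} Take a regular path that contains $W$ and ends with $\ell^\infty$. By (F1) and (F2), the far future of any of its threads is part of a thread of $F(\ell^\infty)$, and therefore does not read $W$. So its orbit has a last visit to $R_0$. By Lemma \ref{l.inverse}(c), the orbit lies in $B_{v_j}$ at all late junctions of $\ell^\infty$. By (F4), some lift $b'$ reads $h\ell^\infty$ from that last visit, for a finite path $h$. Put
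$$b=\alpha^\infty\kappa\,\omega^{(j+1)N}g\,\kappa^-h\,\ell^\infty,$$
with index $0$ at the mark of the first $\kappa$. Let $i$ be the index at which $h$ starts, and shift $b'$ so that it agrees with $b$ on $[i,\infty)$.

We claim that $\pi(b)$ does not visit $R_0$ at positive times. Some thread of $F(b')$ reads $W$ with the mark at $(i,v_0)$. Follow $b$ up to this vertex, and then follow that thread. This gives a lift of $\pi(b)$ that reads $\kappa\omega^N$ with the mark at time $t_i$. Hence $I(b,i)=I_0=I(b',i)$. By Lemma \ref{l.overlap}(a) and (F2), a visit to $R_0$ after time $t_i+T_1$ would give a later visit for $b'$, which is impossible.

Now consider a visit at a time in $(0,t_i+T_1]$. By Lemma \ref{l.overlap}, the corresponding $\alpha^N$ is read during $(0,t_i+T_1)$. In this interval $b$ follows $\omega^\infty$, except for two end intervals of total length at most $T_0+3|g|+T_1$. This bound does not depend on $N$ or $j$. For $N$ large, we contradict \eqref{e.incomp}. The claim is proved.

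\smallskip\noindent
{\sc Step 2: Truncation.} Choose junctions $n_1<n_2<n_3$ in the tail $\ell^\infty$ of $b$ such that:
\begin{enumerate}[$\circ$]
\item $n_2-n_1$ exceeds the number of columns that a reading of $W$ can occupy;
\item every $c\in\Sigma^\#$ that agrees with $b$ on $(-\infty,n_3]$ satisfies $I(c,n_1)\subset I_j$ and $I(c,n_2)\subset I(b,n_2)$.
\end{enumerate}
This is possible by (F1), applied to $\ell^\infty$ and to $b$. Put $e_j=b_{[0,n_3]}$.

\smallskip\noindent
{\sc Step 3: Proof of (a).} Let $c=\alpha^\infty\kappa^-e_jwf_j\kappa^+\omega^\infty$. Its orbit visits $R_0$ at both ends of $e_jwf_j$. Let $n'_2<n'_1$ be the counterparts of $n_2,n_1$ in $f_j$. A reading of $W$ by a thread of $F(c)$ lies over one of the intervals $(-\infty,n_2]$, $[n_1,n'_1]$, $[n'_2,\infty)$.

Apply (F2). In the first case we get a reading in $F(b)$, so by Step 1 the mark is not inside $e_jwf_j$. The third case is symmetric. In the second case we get a reading in $F(\ell^\infty w\ell^\infty)$, which is excluded by Proposition \ref{p.concat}. So $e_jwf_j$ is a $0$-excursion. The half-infinite cases are the same, with two intervals instead of three.

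\smallskip\noindent
{\sc Step 4: Proof of (b).} Two lifts of one orbit that read the same word from the same visit read it at the same times. Suppose that excursions beginning with $e_j$ and $e_{j'}$ are equivalent, with $j<j'$. After their common beginning $\kappa^+\omega^{(j+1)N}$, one lift reads $g$ while the other reads $\omega^N$. For $N$ large, $\omega^N$ lasts longer than $g$, and the power of $\alpha$ in $g$ contradicts \eqref{e.incomp}. Excursions ending with $f_j$ and $f_{j'}$ are treated symmetrically.

If $e_jwf_j$ and $e_jw'f_j$ are equivalent, then so are $\ell w\ell$ and $\ell w'\ell$. By (F3) and Corollary \ref{c.bij}, applied to $\ell^\infty w\ell^\infty$ and $\ell^\infty w'\ell^\infty$, we get $w=w'$. The half-infinite cases follow in the same way.
\end{proof}

By part (b), we may choose $\cL_0$ so that it contains all the paths $e_jwf_j$.

\begin{proof}[Proof of Theorem \ref{t.second}]
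Let $\cH$ be the following multigraph, whose arrows are labelled by paths of $G$. Its vertices, called \emph{hubs}, are $o_0$ and one vertex $o_j$ for each $j\ge1$ with $Y_j\ne\emptyset$. Its arrows are:
\begin{enumerate}[$\circ$]
\item a loop at $o_0$ for each element of $\cL_0$ not of the form $e_jwf_j$;
\item a loop at $o_j$ for each element of $\cL_j$, for $j\geq1$;
\item the arrows $e_j:o_0\to o_j$ and $f_j:o_j\to o_0$.
\end{enumerate}
It is strongly connected. Concatenating labels along a bi-infinite path of $\cH$ gives a regular path of $G$, hence an orbit.

This orbit determines the path of $\cH$ and the times at which it passes through the hubs. Indeed, a path that avoids $o_0$ stays at one hub $o_j$. Its orbit then meets $Y_j$ and avoids $R_0$, and Corollary \ref{c.bij} applies. A path that meets $o_0$ gives a concatenation of $0$-excursions. By Proposition \ref{p.concat}, its orbit visits $R_0$ exactly at the passages through $o_0$. So the orbit determines each excursion up to equivalence. The choice of $\cL_0$ and Proposition \ref{p.join}(b) then determine the arrows. Moreover, by Corollary \ref{c.bij}, every orbit that meets some $Y_j$ is obtained.

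Subdivide each arrow, with label $\ell$, into a path of length $|\ell|$, and map this path onto $\ell$. The result is an irreducible graph with a morphism to $G$, and all its bi-infinite paths are regular. This proves the theorem without local finiteness.

To get local finiteness, we identify some of the new vertices. Consider an arrow from $o$ to $o'$ with label $\ell_0\dots\ell_n$. For $0<i<n$, give its $i$-th vertex the name
$$(o,+,\ell_0\dots\ell_i)\ \text{ if }i\le n/2,\qquad(o',-,\ell_i\dots\ell_n)\ \text{ if }i>n/2.$$
Identify vertices with the same name, and the resulting parallel edges. This defines $\widehat G$ and $\Theta$.

A path from one hub to the next runs through growing prefixes, takes one edge from a prefix to a suffix, and then runs through shrinking suffixes. That middle edge determines the arrow of $\cH$. So these paths correspond bijectively to the arrows, and they repeat no vertex between hubs. It follows that the regular paths of $\widehat G$ are exactly those given by bi-infinite paths of $\cH$.

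Finally, $G$ is locally finite and $|e_j|,|f_j|\ge j$. So each hub is an end of finitely many arrows of any given length. A prefix of length $i$ has one predecessor. Its successors are one-letter extensions, or come from arrows of length at most $2i+1$. Hence it has finite degree. The same holds for suffixes and for hubs, so $\widehat G$ is locally finite.
\end{proof}

\section{Proof of the Main Theorem}

It remains to relate the components $G(\mu)$ to homoclinic classes. We say that a component $G$ of $\cG$ \emph{codes} an orbit if the orbit has a lift in $G$, and that it codes a measure if it codes almost every orbit.

\begin{lemma}\label{l.homo}
\begin{enumerate}[{\rm(a)}]
\item Two ergodic measures coded by the same irreducible component of $\cG$ are homoclinically related.
\item If two ergodic $\chi$-hyperbolic measures $\mu,\nu$ are homoclinically related, then $G(\mu)=G(\nu)$.
\item If $G(\mu)$ and $G(\nu)$ code a common orbit, then $G(\mu)=G(\nu)$.
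\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both measures are $\chi$-hyperbolic by Lemmas \ref{l.meas} and \ref{l.inverse}. Let $x,y$ be typical points for the two measures, with lifts $a,b$ in the component. Let $c$ consist of the past of $a$, a connecting path, and the future of $b$. Put $z=\pi(c)$.

By Lemma \ref{l.inverse}(b) and Birkhoff's theorem, $\Gamma_n$ grows linearly along $b$. By \eqref{e.diff}, the holonomy orbits of $c$ and $b$ approach each other at the rate $e^{-\Gamma_n/4}$. The differences of the roofs are also exponentially small, since $L_n^C\le L_0^Ce^{4C\ve\Gamma_n}$. Hence $z\in W^{cs}(y)$. Symmetrically, $z\in W^{cu}(x)$.

By Lemma \ref{l.inverse}(a), the tangent spaces of these manifolds at $z$ are contained in $E^s_z\oplus\R X(z)$ and $E^u_z\oplus\R X(z)$ respectively. So they meet only along $\R X(z)$. Since $\dim E^u$ is constant along paths, their dimensions add up to $\dim M+1$. Thus the intersection is transverse in $M$. Now exchange $x$ and $y$.

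(b) Take a point of some $B_v$ with a natural lift $a$ in $G(\mu)$ and $a_0=v$. Approximate $a$ by periodic paths of $G(\mu)$. By Lemma \ref{l.inverse}(c), we find a periodic point $p\in B_v$ coded by $G(\mu)$. In the same way we find a periodic point $p'\in B_{v'}$ coded by $G(\nu)$, with $v'\in G(\nu)$. By (a) and transitivity, their orbits are homoclinically related.

Let $z$ be a transverse intersection point of $W^{cu}(p)$ and $W^{cs}(p')$. The closure $\Lambda$ of its orbit is a compact hyperbolic set without zeroes of $X$. The only ergodic measures on $\Lambda$ are those on the two closed orbits, which are $\chi$-hyperbolic. So $\Lambda$ is uniformly hyperbolic at some rate $\chi'>\chi$. The integrals defining $D$ then converge uniformly on $\Lambda$. Hence $\Lambda\subset Y$, and $D$ is continuous on $\Lambda$. The orbit of $z$ therefore meets $B_v$ in the far past and $B_{v'}$ in the far future. By \eqref{e.natural}, there is a path from $v$ to $v'$. Symmetrically there is a path back, so $G(\mu)=G(\nu)$.

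(c) Let $a,b$ be lifts of one orbit in the two components. Take a thread that reads $b$ in the fibre graph $F(a)$ relative to $\cG$. Since $a$ is regular, the thread passes through two distant vertices $(n,u)$ and $(n',u)$ with $a_n=a_{n'}$. Repeat the portion between them periodically. By Lemma \ref{l.thread}, we obtain a closed orbit coded by both components. By (a), it is homoclinically related to both $\mu$ and $\nu$. Now apply (b).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Apply Theorem \ref{t.second} to each of the countably many distinct components $G(\mu)$. Take the disjoint union of the resulting graphs, with roof $r\circ\Theta$ and projection $\pi_r\circ\Theta_r$.

The map $\Theta$ preserves agreement on $[-n,n]$ and sends regular paths to regular paths. So part (1), and the ``only if'' of part (2), follow from Theorem \ref{t.first}. The ``if'' follows from Theorem \ref{t.second} and the ergodic decomposition. Part (3) follows from Theorem \ref{t.second} and Lemma \ref{l.homo}(c). Part (4) follows from Theorem \ref{t.second} and Lemma \ref{l.homo}(a),(b). The last assertion follows from the last assertion of Theorem \ref{t.second}.
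\end{proof}

\section{Diffeomorphisms: proof of Corollary \ref{c.diffeo}}

We first realize the suspension of $f$ by a $C^{1+\beta}$ vector field. Write $f=f_0\circ h$, where $f_0$ is a $C^\infty$ diffeomorphism and $h$ is $C^1$-close to the identity. Let $\rho:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Put $h_t(x)=\exp_x(\rho(t)\exp_x^{-1}h(x))$. The field $(\partial_th_t\circ h_t^{-1},1)$ is of class $C^{1+\beta}$ on the mapping torus $M$ of $f_0$. Its return map to $N\times\{0\}$ is $f$, with return time $1$.

Apply the Main Theorem to this field. We keep the time normalization of Section 2, in which the return time is some $P\ge10$. There is a smooth map $\theta:M\to\R/P\Z$ with $\theta\circ\vf^t=\theta+t$ and $\theta^{-1}(0)=N\times\{0\}$.

For $m$ large, $\theta\circ\pi$ varies by less than $1/100$ on each cylinder $[v]$, and $r$ varies by less than $1/100$ on each cylinder given by an edge. On $[v]$, choose a real lift $\vartheta$ of $\theta\circ\pi$ that stays within $1/100$ of a number in $[0,P)$. Then
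$$\nu(a)=\big(\vartheta(a)+r(a)-\vartheta(\sigma a)\big)/P$$
is an integer. It depends only on the edge $(a_0,a_1)$, and it lies in $(-1,2)$, so it equals $0$ or $1$. Since $\sum_{i<n}\nu(\sigma^ia)$ differs by a bounded amount from $P^{-1}\sum_{i<n}r(\sigma^ia)$, the edges with $\nu=1$ occur with bounded gaps along every path.

Consider the first return map of $\sigma$ to the set $\{a:\nu(\sigma^{-1}a)=1\}$. It is a topological Markov shift whose symbols are the finite paths read between consecutive returns. It is locally compact when $\Sigma$ is. Its regular set and irreducible components correspond to those of $\Sigma$.

The map $a\mapsto\sigma_r^{-\vartheta(a)}(a,0)$ conjugates this shift to the return map of $\sigma_r$ on the cross-section $\pi_r^{-1}(N\times\{0\})$. Composing it with $\pi_r$ gives the coding $a\mapsto\vf^{-\vartheta(a)}\pi(a)$ of $f$. The stated properties follow from the corresponding parts of the Main Theorem. \qed

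\end{document}
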